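\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{Fact}{Fact}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{The Clemens conjecture for sections of K3-fibred Calabi--Yau threefolds
\thanks{2020 {\it Mathematics Subject Classification}. Primary 14J32; Secondary 14C25, 14G05, 14H45.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the finiteness and normal bundle assertions of the Clemens conjecture, in every degree, for the sections of seven families of K3-fibred Calabi--Yau threefolds. In particular, a very general quintic containing a plane has, for each $d$, only finitely many smooth rational curves of degree $d$ that meet the plane $d-1$ times. Each has normal bundle $\cO(-1)\oplus\cO(-1)$ on a small resolution. We also show that on a very general smooth quintic, a smooth rational curve of degree at most $11$ is the only effective cycle in its algebraic equivalence class.
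\end{abstract}

\section*{Introduction}

Clemens \cite{Cl} predicted that a very general quintic threefold carries finitely many smooth rational curves of each degree, all with normal bundle $\cO(-1)\oplus\cO(-1)$. This was proved by Katz \cite{Ka} in degrees up to $7$, by Johnsen and Kleiman \cite{JK1} up to $9$, and by Cotterill \cite{C10,C11} in degrees $10$ and $11$. Ballico and Fontanari \cite{BF} obtained finiteness in degree $12$.

These proofs count the quintics through a given curve, and show that few curves lie on more quintics than expected. Such a count has a limited range. A general rational curve of degree $25$ or more lies on no quintic, and the program of Johnsen and Kleiman \cite{JK2} accordingly stops at degree $24$. The same difficulty arises in any family of Calabi--Yau threefolds: the family has finitely many parameters, while the number of conditions imposed by a curve grows with its degree.

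Ekedahl, Johnsen and Sommervoll \cite{EJS} raised Clemens' problem for complete intersections in $\PP^n\times\PP^1$, which are fibred over $\PP^1$ in K3 surfaces. They constructed isolated rational curves in the fibres. For sections of the fibration, too, the earlier results we know of concern existence. Hassett and Tschinkel \cite{HT} produced a dense set of sections on a very general pencil of quartic surfaces. Li \cite{Li} produced infinitely many isolated sections on a very general hypersurface of bidegree $(4,2)$ in $\PP^3\times\PP^1$. Our main result, Theorem~\ref{main}, treats \emph{all} sections, with no restriction on the degree.

\smallskip
{\it Let $X\subset\PP^n\times\PP^1$ be a very general Calabi--Yau complete intersection threefold whose equations have degree at least $2$ on $\PP^n$, or the K3-fibred small resolution of a very general quintic containing a plane. Then every section of $X\to\PP^1$ has normal bundle $\cO(-1)\oplus\cO(-1)$. In particular, there are finitely many sections of each degree.}
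\smallskip

Thus the generic fibre, a K3 surface over $\CC(t)$, has finitely many rational points of each height. Moreover, each section contributes exactly $1$ to the Gromov--Witten invariant of its class. Two of the seven families are small resolutions of nodal quintics. We also prove that, in every degree, sections have the expected dimension on the Calabi--Yau fourfold of bidegree $(5,2)$ in $\PP^4\times\PP^1$.

We fall short of Clemens' original conjecture, and prove no new case of finiteness on the general smooth quintic. Nor do we treat multisections, or show that distinct sections are disjoint. For the smooth quintic we prove a different strengthening of the known results (Corollary~\ref{alone}): the rigid curves of \cite{Ka,JK1,C10,C11} are not algebraically equivalent to any other effective cycle.

The proof of the main theorem uses no postulation. We regard $X$ as the restriction of the universal K3 surface $\cU\to B$ to a rational curve $\gamma$ in the parameter space $B$, so that sections are lifts of $\gamma$. As $\gamma$ varies, the lifts sweep out a subvariety of $\cU$. If this is all of $\cU$, they are unobstructed. Otherwise it is a family of curves or of points over $B$. We then break $\gamma$ into two pieces, and show that the lift of one piece has nonnegative relative tangent bundle. Deforming multiple covers of that piece would produce rational points on a surface over $\CC(t)$ that visibly has none.

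The idea of breaking a test curve until one piece lifts without conditions comes from Graber, Harris, Mazur and Starr \cite{GHMS}, as does the term ``witness''. The facts about free curves are standard \cite{Ko}. The result on smooth quintics applies Mumford's induced differentials \cite{Mu} to a hyperplane section that is held fixed while the quintic varies.

We work over $\CC$. A \emph{general} point is one outside a proper closed subset, and a \emph{very general} point is one outside a countable union of such subsets. The degree of a curve in $\PP^n\times\PP^1$ is measured by $\cO_{\PP^n}(1)$.

There are three sections. Section~\ref{sec-one} proves an unobstructedness criterion for arbitrary families of surfaces. Section~\ref{sec-two} applies it to Calabi--Yau varieties. Section~\ref{sec-three}, which is independent of the others, concerns smooth quintics.

\section{Lifting free rational curves}\label{sec-one}

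Throughout this section, $B$ is a smooth projective variety and $\pi\colon\cU\to B$ is a surjective morphism of irreducible projective varieties. A \emph{lift} of $\gamma\colon\PP^1\to B$ is a map $f\colon\PP^1\to\cU$ with $\pi f=\gamma$. Equivalently, it is a section of
\[
X_\gamma:=\cU\times_B\PP^1\longrightarrow\PP^1 .
\]

\subsection{Free families}

The map $\gamma$ is \emph{free} if $\gamma^*T_B$ is globally generated. Free maps form a smooth open subset of $\Mor(\PP^1,B)$, whose connected components we call \emph{free families}. For a free family $M$, the evaluation map $M\times\PP^1\to B$ is smooth. Hence a general member of $M$ meets any given dense open subset of $B$, and misses any given closed subset of codimension at least $2$; see \cite[II.3]{Ko}.

\begin{Fact}\label{smooth}
Let $G\to B$ be a dominant morphism with $G$ smooth and irreducible. For general $\gamma\in M$, the fibre product $G\times_B\PP^1$ is smooth, and $G\to B$ is smooth along every lift of $\gamma$.
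\end{Fact}

Indeed, $G\times_B(M\times\PP^1)$ is smooth. By generic smoothness, its general fibre over $M$ is smooth of dimension $\dim G-\dim B+1$. The projection of this fibre to $\PP^1$ is smooth along any section. So along a lift, the fibres of $G\to B$ are smooth of dimension $\dim G-\dim B$.

By a \emph{family of lifts} over $M$ we mean an irreducible component of
\[
\{f\in\Mor(\PP^1,\cU)\mid \pi f\in M\}
\]
that dominates $M$, with its reduced structure. This scheme has countably many components, so every lift of a very general $\gamma\in M$ belongs to a family of lifts.

\begin{Fact}\label{special}
If a very general member of $M$ lifts, then so does every map in the closure of $M$ in $\Mor(\PP^1,B)$.
\end{Fact}

To see this, let $\gamma_0$ be in the closure. There is a smooth pointed curve $(\Delta,0)$ parametrizing a deformation of $\gamma_0$ that lifts over $\Delta\setminus\{0\}$. Since $\cU$ is projective, the resulting rational map $\Delta\times\PP^1\dashrightarrow\cU$ is defined at the generic point of $\{0\}\times\PP^1$. It therefore induces a lift of $\gamma_0$.

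\subsection{The variety swept out by a family of lifts}

Let $I$ be a family of lifts over $M$, and let $\cG\subset\cU$ be the closure of the image of $I\times\PP^1$. It is irreducible and dominates $B$.

A \emph{model} of $\cG$ is a smooth irreducible variety $G$, proper over an open set $B^0\subset B$ whose complement has codimension at least $2$, that coincides with a resolution of $\cG$ over some dense open subset of $B$. For general $f\in I$, the curve $\pi f$ lies in $B^0$, and $f$ meets the locus where $G$ and $\cG$ are isomorphic. So $f$ induces a map $g\colon\PP^1\to G$. By Fact~\ref{smooth}, $g^*T_{G/B}$ is a vector bundle of rank $\dim\cG-\dim B$.

\begin{Lemma}\label{sweep}
For any model $G$ and general $f\in I$, we have $H^1(g^*T_{G/B})=0$.
\end{Lemma}

\begin{proof}
Over a dense open subset of $I$, the maps $g$ form a family whose evaluation map to $G$ is dominant. Hence the general $g$ is free \cite[II.3.10]{Ko}, and $H^1(g^*T_G)=0$. Set $\gamma=\pi f$, and consider
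\[
0\to g^*T_{G/B}\to g^*T_G\to\gamma^*T_B\to0 .
\]
By generic smoothness, $T_fI\to T_\gamma M=H^0(\gamma^*T_B)$ is surjective. This map factors through $H^0(g^*T_G)$. So $H^1(g^*T_{G/B})$ injects into $H^1(g^*T_G)=0$.
\end{proof}

\subsection{Witnesses}

Let $M$ be a free family and let $m\geq1$. The composites $\gamma\circ\varphi$, with $\gamma\in M$ and $\varphi\colon\PP^1\to\PP^1$ of degree $m$, are free and form an irreducible set. Let $mM$ be the free family containing them.

We call $M$ a \emph{witness} for $\cU$ if, for some $m\geq 1$, a very general member of $mM$ does not lift to $\cU$. By Fact~\ref{special}, it suffices to find one map in the closure of $mM$ that does not lift. The members of $M$ itself may well lift.

\begin{Lemma}\label{covers}
Let $M$ be a witness for $\cU$. Let $G$ be a smooth variety over $B$ that admits a $B$-morphism to $\cU$ over a dense open subset of $B$. Let $g\colon\PP^1\to G$ lift a member of $M$, and assume that $G\to B$ is smooth along $g$. Then $g^*T_{G/B}$ has a summand of negative degree.
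\end{Lemma}

\begin{proof}
Suppose not. Then $H^1(\varphi^*g^*T_{G/B})=0$ for every $\varphi\colon\PP^1\to\PP^1$ of degree $m\geq1$. This group contains the obstructions to lifting a deformation of the underlying curve in $B$. So $\Mor(\PP^1,G)\to\Mor(\PP^1,B)$ is smooth at $g\circ\varphi$, and a general member of $mM$ lifts to $G$. Such a member meets the open set over which $G$ maps to $\cU$, so it lifts to $\cU$. This holds for every $m$, a contradiction.
\end{proof}

\subsection{Families of curves and of surfaces}

We say that a free family $M$ \emph{breaks into} free families $M_1$ and $M_2$ if every stable map obtained by joining a member of $M_1$ to a member of $M_2$ at one point is a limit of members of $M$. Such a union always deforms to a free curve \cite[II.7.6]{Ko}. The condition therefore holds whenever $M$ is the only free family in the sum of the homology classes of $M_1$ and $M_2$.

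The next result is the central step.

\begin{proposition}\label{curves}
Suppose $M$ breaks into two witnesses for $\cU$. Then every family of lifts over $M$ sweeps out a subvariety $\cG$ with $\dim\cG-\dim B\geq2$.
\end{proposition}

\begin{proof}
Suppose $r:=\dim\cG-\dim B\leq1$. If $r=1$, let $q$ be the common genus of the components of a general fibre of a resolution of $\cG$.

{\it Choice of a model.} If $r=0$ or $q=0$, let $G$ be any projective resolution of $\cG$. If $q\geq1$, we choose $G$ so that
\begin{equation}\label{nef}
K_{G/B}\cdot Z\geq0\quad\text{for every curve $Z$ contained in a fibre of $G\to B^0$.}
\end{equation}
Such a model exists. A resolution of $\cG$ is smooth over the generic points of all but finitely many prime divisors $D\subset B$. Over each of the remaining discrete valuation rings $\cO_{B,D}$, take the minimal regular model of the generic fibre. Its relative canonical bundle is nef on the closed fibre \cite[\S9.3]{Liu}. (If the generic fibre is geometrically disconnected, work over the integral closure of $\cO_{B,D}$ in its field of constants. This changes the relative canonical bundle only by a line bundle from the base.) Now spread out these finitely many models, glue them to the smooth part of the family, and discard a closed subset of $B$ of codimension at least $2$.

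{\it Degeneration.} Let $M_1$ and $M_2$ be the two witnesses. Dense open subsets of $M_1$ and $M_2$ sweep out dense open subsets of $B$. So we may choose $\gamma_1\in M_1$ and $\gamma_2\in M_2$ that meet, lie in $B^0$, and satisfy the conclusion of Fact~\ref{smooth} for $G$.

By hypothesis, there is a family of curves $\cC\to\Delta$ over a smooth pointed curve, with a map $\cC\to B^0$, whose central fibre is $\gamma_1\cup\gamma_2$ and whose other fibres are general members of $M$. After base change and shrinking, these other fibres lift to a family of maps $g\colon\PP^1\to G$ as in Lemma~\ref{sweep}.

Since $G$ is proper over $B^0$, there is a resolution $\cC'\to\cC$, altering only the central fibre, on which the lift becomes a morphism $\cC'\to G$. The central fibre of $\cC$ is reduced. So that of $\cC'$ has the form $C_1+C_2+Z$, where $C_i$ gives a lift $g_i$ of $\gamma_i$, and $Z$ is an effective divisor whose components are contracted in $B$. By the choice of $\gamma_i$, the map $G\to B$ is smooth along every lift of $\gamma_i$.

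{\it Case 1: $r=0$.} Here $g_1^*T_{G/B}=0$, contradicting Lemma~\ref{covers}.

{\it Case 2: $r=1$ and $q=0$.} Consider the component containing the section $g_1$ of the smooth surface obtained by pulling back $G$ along $\gamma_1$. It is fibred over $\PP^1$ with general fibre $\PP^1$, so it has sections of nonnegative self-intersection. Any of these contradicts Lemma~\ref{covers}.

{\it Case 3: $r=1$ and $q\geq1$.} By Lemma~\ref{sweep}, the line bundle $g^*T_{G/B}$ has degree at least $-1$. Together with \eqref{nef}, this gives
\[
\deg g_1^*K_{G/B}+\deg g_2^*K_{G/B}\ \leq\ \deg g^*K_{G/B}\ \leq\ 1 .
\]
The two degrees on the left are integers, so one of them is at most $0$. For that index $i$ we have $\deg g_i^*T_{G/B}\geq0$, again contradicting Lemma~\ref{covers}.
\end{proof}

\begin{thm}\label{criterion}
Assume that $\cU$ is smooth, that $\dim\cU=\dim B+2$, and that the free family $M$ breaks into two witnesses for $\cU$. Let $\gamma\in M$ be very general, and assume that $X_\gamma$ has trivial canonical bundle. Then every section of $X_\gamma\to\PP^1$ has normal bundle $\cO(-1)\oplus\cO(-1)$.
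\end{thm}

\begin{proof}
Let $I$ be a family of lifts over $M$. By Proposition~\ref{curves}, it sweeps out $\cU$. Apply Lemma~\ref{sweep} with $G=\cU$. For general $f\in I$, the normal bundle $N=f^*T_{\cU/B}$ of the corresponding section has $H^1(N)=0$. It has rank $2$, and degree $-2$ by adjunction. Hence $N\cong\cO(-1)\oplus\cO(-1)$.

In particular $H^0(N)=0$, so $\dim I=\dim M$. The proper closed subset of $I$ where the conclusion may fail therefore does not dominate $M$. There are countably many families of lifts, so a very general $\gamma$ avoids the images of all these subsets.
\end{proof}

\section{Sections of Calabi--Yau fibrations}\label{sec-two}

We consider two kinds of threefolds.

\begin{enumerate}
\item[(a)] Complete intersections in $\PP^n\times\PP^1$ of $n-2$ hypersurfaces of bidegrees $(D_i,e_i)$, where
\[
D_i\geq2,\qquad e_i\geq0,\qquad \sum D_i=n+1,\qquad \sum e_i=2 .
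\]
There are six such families. Their fibres are K3 surfaces of type $(4)$, $(2,3)$ or $(2,2,2)$. The family with bidegrees $(2,1),(3,1)$ consists of small resolutions of quintics containing a quartic del Pezzo surface.

\item[(b)] The threefolds
\begin{equation}\label{resolution}
\{\,tx_0-sx_1=0,\ \ sA_0+tA_1=0\,\}\subset\PP^4\times\PP^1,
\end{equation}
where $A_0$ and $A_1$ are quartic forms. Such a threefold is a small resolution of the $16$-nodal quintic $x_0A_0+x_1A_1=0$, which is the general quintic containing the plane $\Pi=\{x_0=x_1=0\}$.
\end{enumerate}

In this section we prove the following theorem.

\begin{thm}\label{main}
Let $X$ be a very general threefold of type {\rm(a)} or {\rm(b)}. Then every section of $X\to\PP^1$ has normal bundle $\cO(-1)\oplus\cO(-1)$, and for every $d$ there are finitely many sections of degree $d$. In case {\rm(b)}, sections exist in infinitely many degrees.
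\end{thm}

The fibration in \eqref{resolution} is the projection from $\Pi$. It has degree $1$ on a smooth curve of degree $d$ that meets $\Pi$ in a scheme of length $d-1$. So we obtain the following consequence.

\begin{cor}
Let $F\subset\PP^4$ be a very general quintic containing a plane $\Pi$. For every $d\geq1$, only finitely many smooth rational curves of degree $d$ on $F$ meet $\Pi$ in a scheme of length $d-1$. The proper transform of each on \eqref{resolution} has normal bundle $\cO(-1)\oplus\cO(-1)$.
\end{cor}

Some condition on the equations is necessary. Let $X$ have bidegrees $(4,0),(1,2)$ in $\PP^4\times\PP^1$, so that $X$ lies over a quartic threefold $V$. For a general line $L\subset V$, the curve $X\cap(L\times\PP^1)$ is a section, and these sections move with $L$. This is a variant of Voisin's families of rational curves on the double octic \cite{Vo}.

\subsection{Initial reductions}

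Sections of a given degree are parametrized by a scheme of finite type, so finiteness follows from the assertion about normal bundles. By Theorem~\ref{criterion}, it suffices to write $X=X_\gamma$, with $\gamma$ very general in a free family that breaks into two witnesses.

To find witnesses we use a classical remark.

\begin{Fact}\label{norm}
If $c_j\in\CC(t)$ has order exactly $j$ at $t=0$, then the form $\sum_{j=0}^{D-1}c_jy_j^D$ has no nontrivial zero over $\CC(t)$.
\end{Fact}

Indeed, the nonzero terms of the sum have orders that are distinct modulo $D$.

\subsection{Complete intersections of type (a)}

Let $B=\prod_i|\cO_{\PP^n}(D_i)|$, and let $\cU\subset\PP^n\times B$ be the universal intersection. It is a fibre product of projective bundles over $\PP^n$, so it is smooth. The maps $\PP^1\to B$ of a given multidegree form a single free family, and $X=X_\gamma$ with $\gamma$ very general of multidegree $(e_i)$.

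Let $M_i$ be the family of maps that embed $\PP^1$ as a line in the $i$th factor and are constant in the others. Since $\sum e_i=2$, the family of $\gamma$ breaks into $M_i$ and $M_j$ for some $i$ and $j$, possibly equal.

To show that $M_i$ is a witness, we need a system of equations with no nontrivial solution over $\CC(t)$, in which the $i$th equation depends on $t$ and the others do not. Such a system defines a member of $mM_i$, for some $m\geq 1$, that does not lift. There are four cases.
\[
\begin{array}{c|l|l}
(D_i)&\text{moving equation}&\text{constant equations}\\ \hline
(4)&x_0^4+tx_1^4+t^2x_2^4+t^3x_3^4&\text{none}\\
(2,3)&(x_2-tx_1)^3+tx_3^3+t^2x_4^3&x_0^2-x_1x_2\\
(2,3)&(x_3-tx_1)^2-t(x_4-tx_2)^2&x_0^3+x_1^2x_3+x_2x_4^2\\
(2,2,2)&(x_4-tx_1)^2-t(x_5-tx_3)^2&x_0^2-x_1x_4,\ \ x_2^2-x_3x_5
\end{array}
\]
In each row, Fact~\ref{norm} shows that the linear forms appearing in the moving equation must vanish. This settles the first row. In the other rows, the constant equations then become, respectively,
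\[
x_0^2-tx_1^2;\qquad x_0^3+tx_1^3+t^2x_2^3;\qquad x_0^2-tx_1^2,\ \ x_2^2-tx_3^2 .
\]
By Fact~\ref{norm} again, all the coordinates vanish. This proves Theorem~\ref{main} in case (a).

\subsection{Quintics containing a plane}

Here the product of the two linear systems will not serve as a base. A quartic threefold contains lines, so each of its hyperplane sections over $\CC(t)$ has a rational point. Instead, let
\[
B=\{(H,S)\mid H\subset\PP^4\text{ a hyperplane},\ S\in|\cO_H(4)|\},
\]
and let $\cU=\{(x,H,S)\mid x\in S\}$. Then $B$ is a projective bundle over $\check\PP^4$, and $\cU$ is a projective bundle over the variety of pairs $x\in H$. So both are smooth.

A map $\gamma\colon\PP^1\to B$ consists of a rank-$4$ subbundle $\cV\subset\cO^5$, say of degree $-a$, and a nowhere vanishing section of $(\Sym^4\cV^*)(b)$, taken up to scalars. Call $(a,b)$ the \emph{type} of $\gamma$. It determines, and is determined by, the homology class of $\gamma$, and it is additive.

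Suppose $b\geq0$. Then $(\Sym^4\cV^*)(b)$ is globally generated, and so has no $H^1$. The maps of type $(a,b)$ therefore form an open subset of a projective bundle over the space of degree-$a$ maps to $\check\PP^4$. They are all free, since $\gamma^*T_B$ is an extension of the pullback of $T_{\check\PP^4}$ by a quotient of $(\Sym^4\cV^*)(b)$. Thus they form a single free family $M_{a,b}$. In particular, $M_{1,1}$ breaks into $M_{1,0}$ and $M_{0,1}$.

When $a=1$, the equation of the moving hyperplane gives an exact sequence
\[
0\to H^0(\cO_{\PP^4}(3))\otimes\cO\to H^0(\cO_{\PP^4}(4))\otimes\cO(1)\to(\Sym^4\cV^*)(1)\to0 .
\]
So every section of $(\Sym^4\cV^*)(1)$ is the restriction of some $sA_0+tA_1$. Up to a projective transformation, the very general threefold \eqref{resolution} is therefore $X_\gamma$ with $\gamma\in M_{1,1}$ very general.

It remains to check that both pieces are witnesses.

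For $M_{0,1}$, take the constant hyperplane $x_4=0$ and the quartic $\sum_{j=0}^3s^{3-j}t^jx_j^4$. This is a map of type $(0,3)$, and by Fact~\ref{norm} it does not lift.

For $M_{1,0}$, take the hyperplane $\sum_{j=0}^4s^{4-j}t^jx_j=0$. Then $\cV\cong\cO(-1)^4$. In the corresponding fibre coordinates $y_0,\dots,y_3$, a section of $\Sym^4\cV^*$ is a quartic whose coefficients are forms of degree $4$ in $s$ and $t$. The section
\[
(s^4+t^4)\,y_0^4+s^3t\,y_1^4+s^2t^2\,y_2^4+st^3\,y_3^4
\]
vanishes nowhere. It defines a map of type $(4,0)$, which by Fact~\ref{norm} does not lift.

This proves the assertions on normal bundles and finiteness in case (b).

\subsection{Existence of sections}

We keep the notation of the preceding subsection. Hassett and Tschinkel \cite[Prop.~8, Cor.~10, and their proofs]{HT} show that a very general pencil of quartic surfaces has sections $\sigma$ of arbitrarily large degree whose normal bundle has no $H^1$. This bundle has degree $-1$, so it is $\cO\oplus\cO(-1)$. Place the pencil in the hyperplane $x_4=0$. Then $\sigma$ lifts a map of type $(0,1)$.

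Let $S=\{Q=0\}$ be a smooth member of the pencil, and let $x\in S$ be the point cut out by $\sigma$. The summand $\cO$ picks out a line in $T_xS$. Choose coordinates so that $x=(1:0:0:0)$, so that $Q\equiv x_0^3x_1$ modulo $(x_1,x_2,x_3)^2$, and so that this line is not spanned by $\partial/\partial x_2$. The quartic threefold
\[
V=\{Q+x_2x_4^3+x_0x_3x_4^2=0\}
\]
contains the line $L=\{x_1=x_2=x_3=0\}$ and is smooth along it. The bundle $N_{L/V}$ is the kernel of
\[
(x_0^3,\ x_4^3,\ x_0x_4^2)\colon\cO(1)^3\to\cO(4).
\]
The three cubics are linearly independent, so $N_{L/V}\cong\cO\oplus\cO(-1)$. The summand $\cO$ is spanned by $(0,x_0,-x_4)$, whose value at $x$ is $\partial/\partial x_2$.

Cutting $V$ with the pencil of hyperplanes $\langle x_0,x_4\rangle$ gives a map of type $(1,0)$ through the point $S\in B$, and $L$ is a lift of it. Join $L$ to $\sigma$ at $x$. On the resulting nodal curve, $T_{\cU/B}$ has Euler characteristic $0$. It has no nonzero sections, because the two trivial summands have different fibres at the node. Hence its $H^1$ vanishes, and the lift extends over any smoothing of the underlying curve in $B$. So a general member of $M_{1,1}$ has a lift of degree $\deg\sigma+1$. The proof of Theorem~\ref{main} is complete.\qed

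\subsection{Fibrations in quintic threefolds}

The method also applies when the fibres are quintic threefolds. Rational curves on a Calabi--Yau fourfold have expected dimension $1$.

\begin{thm}\label{fourfold}
Let $X\subset\PP^4\times\PP^1$ be a very general hypersurface of bidegree $(5,2)$. Then every irreducible component of the space of sections of $X\to\PP^1$ has dimension $1$.
\end{thm}

\begin{proof}
Let $\cU\to B=\PP^{125}$ be the universal quintic, and let $M$ be the family of maps of degree $2$. The form $\sum_{j=0}^4t^jx_j^5$ defines a map of degree $4$ that does not lift. So both $M$ and the family of lines are witnesses, and $M$ breaks into two copies of the latter.

The normal bundle of a section has rank $3$ and degree $-2$. Its Euler characteristic is $1$, so every component has dimension at least $1$. Suppose some family of lifts over $M$ has general fibres of dimension at least $2$. Let $\cG$ be the variety it sweeps out. Lemma~\ref{sweep} shows that $\cG\neq\cU$. By Proposition~\ref{curves}, $\cG$ therefore has relative dimension $2$.

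Let $G$ be a projective resolution of $\cG$. For a general lift $g$, Lemmas~\ref{sweep} and~\ref{covers} give $g^*T_{G/B}\cong\cO(a)\oplus\cO(-1)$. This bundle has at least two independent sections, so $a\geq1$.

The nearby lifts of the same conic form a smooth family of dimension $a+1$. By semicontinuity and Lemma~\ref{covers}, they all have the same splitting type. So they sweep out a surface. On a resolution of this surface they are sections of positive self-intersection, since they move in a family of dimension at least $2$. A fibration in curves of positive genus has no such section. So the fibres of the surface over $\PP^1$ are rational. It follows that the components of a general fibre of $G\to B$ are uniruled.

Now take the maximal rationally connected fibration of $G$ relative to $B$ \cite[IV.5]{Ko}. After replacing $G$ by a blowup, we obtain morphisms of smooth projective varieties $G\to R\to B$, where $G\to R$ has rationally connected general fibre and $\dim R\leq\dim B+1$. By the Graber--Harris--Starr theorem and specialization, every map from a smooth curve to $R$ lifts to $G$; see \cite{GHS,GHMS}. So every curve in $B$ that lifts to $R$ also lifts to $\cU$. The family of lines is therefore a witness for $R$. But a general conic lifts to $R$, which contradicts Proposition~\ref{curves} applied to $R\to B$.
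\end{proof}

\section{Curves on a very general smooth quintic}\label{sec-three}

Clemens' conjecture says that a rational curve is an isolated point of the Hilbert scheme. In this section we show that curves of low degree are rigid in a much stronger sense.

\begin{thm}\label{torelli}
Let $X\subset\PP^4$ be a very general quintic, and let $C\subset X$ be a smooth curve, of any genus, with
\[
H^0(N_{C/X})=0,\qquad H^1(N_{C/\PP^4}(-1))=0,\qquad H^1(\mathcal I_{C/\PP^4}(4))=0 .
\]
Let $C'$ be an effective one-cycle on $X$ such that a nonzero multiple of $C-C'$ is algebraically equivalent to zero. Then $C'=C$.
\end{thm}

\begin{cor}\label{alone}
On a very general quintic threefold, a smooth rational curve of degree at most $11$ is the only effective cycle in its algebraic equivalence class.
\end{cor}

\begin{proof}[Proof of the corollary]
In these degrees, the incidence scheme of smooth rational curves and quintics is irreducible, and $N_{C/X}\cong\cO(-1)\oplus\cO(-1)$; see \cite[Thm.~0.1]{C11}. So $C$ is a general rational curve of its degree $d$ in $\PP^4$. It is projectively normal if $d\leq4$, and has maximal rank otherwise \cite{BE}. Since $4d+1\leq70$, we get $H^1(\mathcal I_{C/\PP^4}(4))=0$. Finally, $N_{C/\PP^4}(-1)$ is a globally generated bundle on $\PP^1$, so it has no $H^1$.
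\end{proof}

\begin{proof}[Proof of the theorem]
Let $F$ be the equation of $X$, and let $d=\deg C=\deg C'$. Since $X$ is very general, the cycles and the algebraic equivalence spread out. That is, there are an irreducible variety $T$, \'etale over the space of smooth quintic forms, a point $o\in T$ over $F$, and families of cycles $\cC,\cC'$ on the corresponding family $p\colon\mathcal X\to T$. These families specialize to $C,C'$ at $o$, and a fixed nonzero multiple of $\cC-\cC'$ is algebraically trivial on every fibre. We may assume that each irreducible component of $C'$ spreads out to a flat family of reduced curves.

Choose a general hyperplane $H=\{l=0\}$, and set $S=X\cap H$. Let $\Lambda\subset T$ be the preimage of the affine space
\[
F+l\cdot H^0(\cO_{\PP^4}(4)).
\]
Every quintic parametrized by $\Lambda$ contains the same smooth surface $S$. Replace $\Lambda$ by a connected \'etale neighbourhood of $o$. Then $\cC$ and $\cC'$ cut out on $S$ families of zero-cycles
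\[
\sum_{i=1}^d u_i\qquad\text{and}\qquad\sum_{j=1}^e n_jv_j,
\]
where $u_i,v_j\colon\Lambda\to S$ are morphisms and the $n_j$ are positive integers with sum $d$. We may assume that the points $u_i(o)$ are distinct, and likewise the points $v_j(o)$.

{\it Step 1: the differential of $(u_1,\dots,u_d)\colon\Lambda\to S^d$ is surjective at $o$.} Let tangent vectors to $S$ be given at the points of $C\cap H$. Since $H^1(N_{C/\PP^4}(-1))=0$, they are the values of a section $\xi$ of $N_{C/\PP^4}$. The section $dF(\xi)$ of $\cO_C(5)$ vanishes on $C\cap H$, so it is divisible by $l$. Since $H^1(\mathcal I_{C/\PP^4}(4))=0$, there is a quartic $P$ with
\[
dF(\xi)+lP|_C=0 .
\]
Thus $\xi$ is a first-order deformation of $C$ inside $F+\epsilon lP$. It is the only one, because $H^0(N_{C/X})=0$. So the tangent vector $lP$ to $\Lambda$ moves the points $u_i$ in the given way.

{\it Step 2: for every $\eta\in H^0(\Omega^2_S)$,}
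\begin{equation}\label{forms}
\sum_i u_i^*\eta=\sum_j n_j\,v_j^*\eta .
\end{equation}
By Griffiths \cite{Gr}, the Abel--Jacobi map of a very general quintic vanishes on algebraically trivial cycles. So the normal function of $\cC-\cC'$ is torsion, and its class in $H^1(T,R^3p_*\QQ)$ is zero. The class of $\cC-\cC'$ in $H^4(\mathcal X,\QQ)$ therefore lies in the second step of the Leray filtration.

Now $R^2p_*\QQ$ is spanned by the hyperplane class $h$. By functoriality of the Leray filtration, the restriction of our class to $\Lambda\times S$ lies in
\[
\bigl(H^2(\Lambda)\otimes h\bigr)\oplus\bigl(H^4(\Lambda)\otimes1\bigr).
\]
Since $h\cup\eta=0$, this correspondence annihilates $\eta$. So the two sides of \eqref{forms} have the same class in $H^2(\Lambda,\CC)$. Both extend to holomorphic forms on a smooth compactification of $\Lambda$, because $S$ is projective. Such forms inject into $H^2(\Lambda,\CC)$ by \cite[3.2.13]{De}, and \eqref{forms} follows.

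{\it Step 3: comparison of ranks.} We have $\Omega_S^2\cong\cO_S(1)$, so $\eta$ corresponds to a linear form on $H$. Suppose $\eta$ vanishes at none of the points $u_i(o)$. By Step 1, the left side of \eqref{forms} then has rank $2d$ at $o$. The rank of the right side is at most twice the number of indices $j$ with $\eta(v_j(o))\neq0$. Hence $e=d$, every $n_j$ equals $1$, and $\eta$ vanishes at none of the points $v_j(o)$.

If some $v_j(o)$ were not among the $u_i(o)$, we could choose a linear form vanishing at $v_j(o)$ and at none of the $u_i(o)$. This would contradict the preceding paragraph. So $C'\cap H=C\cap H$ as cycles. Since $H$ is general, $C'=C$.
\end{proof}

\end{document}
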